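\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\M}{\mathbb M}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sH}{\mathsf H}
\newcommand{\sK}{\mathsf K}
\newcommand{\Keff}{\mathcal K^{\rm eff}}
\newcommand{\weak}{\rightharpoonup}
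\newcommand{\step}[2]{\smallskip\noindent{\bf Step #1: \em #2.}}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title[Homogenization of perfect plasticity without periodicity]{Effective quasistatic evolution models for perfectly plastic bodies and plates with arbitrary microstructure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A compactness theorem is established for the homogenization of Prandtl--Reuss perfect plasticity, both for three-dimensional bodies and for plates of vanishing thickness. The elasticity tensors and the yield sets are only assumed to be measurable and uniformly bounded. Along a subsequence independent of the loading, all quasistatic evolutions with subcritical loads converge to solutions of one local macroscopic model, whose stress is unique. The diffuse part of the strain rate drives a pointwise hysteresis law, and the singular part obeys a slip law without memory. The hysteresis law is a limit of periodic cell laws, computed on a cell with fractal boundary.
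\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the homogenization of perfect plasticity when nothing is known about the microstructure. We consider compliance tensors $\A_n(x)$ and yield sets $K_n(x)$ which are merely measurable and uniformly bounded, and we study the limit as $n\to\infty$ of the Prandtl--Reuss equations
\[
-\dv\sigma_n=f,\qquad Eu_n=\A_n\sigma_n+p_n,\qquad \dot p_n\in N_{K_n(x)}\big((\sigma_n)_{\dev}\big).
\]
The material fills either a fixed three-dimensional body or a plate whose thickness $h_n$ tends to zero. In the second case, no relation is imposed between $h_n$ and the length scales of the microstructure.

For linear elliptic problems this question is settled by the compactness theorem for $H$-convergence \cite{MT}: a subsequence of the coefficients has a limit which is again a local constitutive law and which serves for all data. Versions for elastic plates are proved in \cite{DV,BV}. Moreover, every limit can be approximated pointwise by periodic composites. This result, which goes back to Dal Maso and Kohn, can be found in \cite{Rai} and, for plates, in \cite{BV}.

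In plasticity, it has been understood since \cite{Su87} that the effective law of a periodic composite involves infinitely many internal variables. In the presence of hardening, periodic media are treated in \cite{MiT}. Media with an averaging property, such as stationary random ones, are the subject of \cite{HS16,HS18}, where the effective law is a hysteresis operator. Without hardening the strains are only measures. For static problems it is known that limits may then contain terms living on null sets; see \cite{BS,BDM} and, for recent results in $BD$, \cite{DMD}.

Perfectly plastic evolutions in periodic composites with regular interfaces were homogenized in \cite{FG14}, on the basis of \cite{FG12}. The starting point of the present work is \cite{BDV1}, where Bu\v{z}an\v{c}i\'c, Davoli and Vel\v{c}i\'c combined that approach with the dimension reduction of \cite{DM} for plates whose thickness and period are comparable. The other regimes are studied in \cite{BDV2} under an ordering of the phases, and a related vanishing hardening limit in \cite{BVZ}. All these limits are two-scale systems. Recently, Francfort and Giacomini \cite{FG26} have pointed out two limitations of the theory: it is tied to periodicity, and it is not easily reduced to the macroscopic scale. They relate the two-scale and one-scale descriptions for the static, scalar, periodic problem.

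Here we treat the vectorial evolution problem without periodicity, and we obtain a limit posed on the macroscopic domain. To our knowledge, no general compactness theorem was available for perfectly plastic evolutions, either in bulk or for plates.

We now describe the results. Denote by $s$ the macroscopic stress and by $\cE u$ the macroscopic strain. For plates these are the pair of membrane forces and bending moments, and the pair of membrane strain and curvature. Our main result, Theorem \ref{main}, states that along a subsequence the limit is governed by the equilibrium equations and by
\begin{equation}\label{intro}
\begin{gathered}
s=J(x)^*\Sigma,\qquad J(x)\,\cE^a\dot u-\dot\Sigma\in N_{\sK(x)}(\Sigma)\quad\text{almost everywhere},\\
s\in\Keff,\qquad [\hat s:\cE\dot u]^s\le[s:\cE\dot u]^s\quad\text{for every }\hat s\in\Keff .
\end{gathered}
\end{equation}
The first line is a pointwise hysteresis law, with a state $\Sigma(t,x)$ confined to a convex subset $\sK(x)$ of $\ell^2$. It sees only the absolutely continuous part of the strain rate. The second line is an inequality between singular measures, and it governs slips and plastic hinges. The set $\Keff$ depends only on the yield sets. Thus oscillations and concentrations decouple: the former carry all the memory, while the latter behave in a rigid-plastic way. The theorem covers all body forces below the collapse load of the limit model, and it includes the convergence of the elastic energy densities. The second line of \eqref{intro} is not determined by the first (Remark \ref{rem:layer}).

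In Theorem \ref{thm:per} we show that the hysteresis law is, at almost every point, a limit of cell laws of periodic composites made of the same materials. For plates, these are cell laws of the type found in \cite{BDV1}. Periodization on cubes can lower the strength by a fixed amount, because slip concentrates on the faces. We use instead a cell bounded by von Koch curves, on which no $BD$ function can slip.

The proofs follow the idea of oscillating test functions of \cite{MT}, and use the stress formulation of \cite{Joh,Mor,Su81} and the duality of \cite{Anz,KT,Dem}. The limit state space is constructed in the spirit of convergence in varying Hilbert spaces \cite{KS}. Two further tools are needed. The first is a div--curl lemma for strains bounded in $L^1$ which survives the vanishing thickness (Proposition \ref{divcurl}). The second is a maximal choice of oscillating stresses, which replaces the periodicity cell (Proposition \ref{sat}).

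Sections \ref{prel} and \ref{setting} contain preliminaries and the setting. The compactness results are proved in Section \ref{compactness}. The effective material is constructed in Section \ref{statics}, and the convergence of the evolutions is proved in Section \ref{dynamics}. Section \ref{periodic} is devoted to periodic approximation.

\section{Preliminaries}\label{prel}

\subsection{Notation}
We denote by $\M$ the space of symmetric $3\times3$ matrices, by $\M_{\dev}$ its subspace of trace-free matrices, and by $\xi_{\dev}$ the projection of $\xi$ onto $\M_{\dev}$. The symbol $\odot$ stands for the symmetrized tensor product, $Ev$ for the symmetric gradient, and $\|\cdot\|_p$ for the $L^p$ norm. We set $I:=(-\frac12,\frac12)$. For a measure $\mu$, we write $\mu^a$ for the density of its absolutely continuous part and $\mu^s$ for its singular part. The normal cone $N_{\sK}(\Sigma)$ to a convex set $\sK$ consists of the vectors $\Xi$ with $\langle\Xi,\Theta-\Sigma\rangle\le0$ for all $\Theta\in\sK$. Constants $C$ do not depend on $n$ or on time, and subsequences are not relabeled.

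\subsection{$BD$ and $BH$ functions}
We use the spaces of functions with bounded deformation and with bounded Hessian as in \cite{Tem}. On a bounded Lipschitz domain $O$ in dimension two or three, $BD(O)$ embeds compactly into $L^{4/3}$. The Poincar\'e--Korn inequality $\|v\|_{4/3}\le C|Ev|(O)$ holds after subtraction of a rigid motion. No subtraction is needed if $v$ vanishes on an open part of $\partial O$, and a constant suffices if $v$ is periodic in at least two variables. In dimension $d$, the measure $|Ev|$ vanishes on $\mathcal H^{d-1}$-null sets \cite{ACD}.

\subsection{Sweeping processes}
The next result is due to Moreau \cite{Mor}. The source term is removed by translating the sets.

\begin{theorem}\label{moreau}
Let $\cC(t)$, $t\in[0,T]$, be nonempty closed convex subsets of a Hilbert space $\sH$, which are $L$-Lipschitz in $t$ for the Hausdorff distance. Let $g\in L^1(0,T;\sH)$ and $\Sigma_0\in\cC(0)$. There is a unique absolutely continuous $\Sigma$ with $\Sigma(0)=\Sigma_0$, $\Sigma(t)\in\cC(t)$ and $g-\dot\Sigma\in N_{\cC(t)}(\Sigma)$ a.e. It satisfies $|\dot\Sigma|\le L+2|g|$.
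\end{theorem}

\begin{definition}
Let $\E$ be a Euclidean space. A \emph{sweeping law} consists of a Hilbert space $\sH$, a closed convex set $\sK\subset\sH$ containing $0$, and a linear map $J:\E\to\sH$. Its \emph{hysteresis operator} associates with an absolutely continuous $e:[0,T]\to\E$ the function $\cS[e]:=J^*\Sigma$, where
\[
\Sigma(0)=0,\qquad \Sigma(t)\in\sK,\qquad J\dot e-\dot\Sigma\in N_{\sK}(\Sigma).
\]
\end{definition}

This operator is causal and rate-independent. It describes a material with plastic strain $P=Je-\Sigma\in\sH$, free energy $\frac12|Je-P|^2$, and elastic domain $\sK$.

\begin{lemma}\label{hilbert}
Let $\sK$ be a nonempty closed convex subset of a Hilbert space, and let $\delta\ge0$. If $\dist^2(\Xi,\sK)\le|\Xi-\Sigma|^2+\delta$ for a dense set of vectors $\Xi$, then $\Sigma\in\sK$.
\end{lemma}

\begin{proof}
The inequality extends to all $\Xi$. Let $\Theta$ be the projection of $\Sigma$ onto $\sK$ and take $\Xi=\Sigma+\lambda(\Sigma-\Theta)$ with $\lambda>0$. The projection of $\Xi$ is again $\Theta$. Hence $(1+2\lambda)|\Sigma-\Theta|^2\le\delta$ for every $\lambda$, and $\Sigma=\Theta$.
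\end{proof}

\subsection{Auxiliary claims about Lipschitz domains}\label{aux}
Let $O\subset\R^3$ be a bounded domain which is Lipschitz or star-shaped with respect to a ball. For $g\in L^2(O)$ with zero mean, Bogovski\u\i's operator gives $v\in H^1_0(O;\R^3)$ with $\dv v=g$ and $\|\nabla v\|_{4/3}\le C\|g\|_{4/3}$. In the star-shaped case, $C$ depends only on the ratio between the diameter of $O$ and the radius of the ball \cite[Section III.3]{Gal}.

Let $\omega\subset\R^d$ be a bounded Lipschitz domain. Every point of $\R^d$ is the centre of a ball $B$ for which there is an \emph{inward mollifier} $\eta_\epsilon$. By this we mean that, for small $\epsilon$ and every $g$ vanishing outside $\omega$, the support of $\eta_\epsilon*g$ meets $\overline B$ in a compact subset of $\omega$. It suffices to choose the kernel with support in a suitable cone.

\section{Setting of the problem}\label{setting}

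\subsection{The rescaled problem}
Let $\omega\subset\R^d$ be a bounded, connected, open set with Lipschitz boundary. We treat two cases at the same time.
\begin{itemize}
\item[(B)] \emph{Bodies}: $d=3$, $\Omega:=\omega$, and $E_n:=E$.
\item[(P)] \emph{Plates}: $d=2$, $\Omega:=\omega\times I$, and $E_n:=\Lambda_{h_n}E$, where $0<h_n\le1$ and $h_n\to0$. The operator $\Lambda_h$ multiplies the entries $13,23,31,32$ of a matrix by $1/h$ and the entry $33$ by $1/h^2$.
\end{itemize}
Case (P) is the usual rescaling \cite{DM,BDV1}. If $v$ is a displacement of $\omega\times h_nI$ and $u(x):=(v_1,v_2,h_nv_3)(x',h_nx_3)$, then $E_nu(x)=(Ev)(x',h_nx_3)$.

The macroscopic variable is called $x'$, so that $x=(x',x_3)$ in case (P) and $x'=x$ in case (B). For $U\subset\R^d$ we set $\Omega_U:=U\times I$ in case (P) and $\Omega_U:=U$ in case (B). We write $\langle g\rangle_I$ for the average of $g$ over $x_3\in I$ in case (P), and for $g$ itself in case (B). Local spaces on $\Omega_{\R^d}$ refer to the sets $\Omega_B$, with $B$ a ball.

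For a bounded open set $U$, let $V(U)$ consist of the fields in $H^1(\Omega_U;\R^3)$ which vanish for $x'$ outside a compact subset of $U$. Let $V$ be the closure of $V(\omega)$ in $H^1$. Its elements are extended by zero outside $\Omega$. For $\tau\in L^2(\Omega_U;\M)$ and $f\in L^4(\Omega_U;\R^3)$, we write $-\dv_n\tau=f$ in $U$ if
\[
\int\tau:E_nv\,dx=\int f\cdot v\,dx\qquad\text{for every }v\in V(U).
\]
When no set is mentioned, $U=\omega$. In case (P), this includes the absence of tractions on the two faces.

\subsection{The materials}
The compliance $\A_n$ is a measurable map from $\Omega$ into the symmetric operators on $\M$, and $\C_n:=\A_n^{-1}$. The yield set $K_n$ is a measurable map from $\Omega$ into the closed convex subsets of $\M_{\dev}$. Our only assumption is that, for some $\alpha>0$ and $0<r\le R$,
\begin{equation}\label{bounds}
\alpha|\xi|^2\le\A_n(x)\xi:\xi\le\alpha^{-1}|\xi|^2\quad(\xi\in\M),\qquad B_r\subset K_n(x)\subset B_R ,
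\end{equation}
where $B_r$ and $B_R$ are closed balls of $\M_{\dev}$ centred at $0$. A field $\tau$ is \emph{plastically admissible} if $\tau_{\dev}(x)\in K_n(x)$ a.e. We set
\[
\cK_n:=\{\tau\in L^2(\Omega;\M):\ \tau\text{ is plastically admissible and }\dv_n\tau\in L^4\}.
\]

\subsection{Macroscopic displacements and stresses}
In case (B), a \emph{macroscopic displacement} is a field $v\in BD_{\rm loc}(\R^3)$. We set $\E:=\M$ and $\cE v:=Ev$, and $\iota$ is the identity of $\M$. In case (P), it is a Kirchhoff--Love field
\[
v=(\bar v-x_3\nabla v_3,\,v_3),\qquad \bar v\in BD_{\rm loc}(\R^2),\quad v_3\in BH_{\rm loc}(\R^2).
\]
These are exactly the $BD_{\rm loc}$ fields with $(Ev)_{i3}=0$ for $i=1,2,3$, see \cite{DM}. In this case we set
\[
\E:=\M^{2\times2}_{\rm sym}\times\M^{2\times2}_{\rm sym},\qquad \cE v:=(E\bar v,D^2v_3),\qquad \iota(a,b):=\begin{pmatrix}a-x_3b&0\\0&0\end{pmatrix}.
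\]
In both cases $E_nv=Ev=\iota\cE v$. The \emph{resultant} $\cM\tau$ of a stress $\tau$ is the $\E$-valued function of $x'$ defined by $\cM\tau\cdot e:=\langle\tau:\iota e\rangle_I$ for $e\in\E$.

Let $\cZ$ be the space of macroscopic displacements which vanish outside $\Omega$ and, in case (B), satisfy $\dv z\in L^2(\R^3)$. Its norm is $|\cE z|(\R^d)$, to which $\|\dv z\|_2$ is added in case (B). The measure $\cE z$ may charge $\partial\omega$, which accounts for slip at the boundary.

A \emph{macroscopic stress on $U$} is a field $s\in L^4(U;\E)$ with two properties. First, $s_{\dev}$ is bounded in case (B), and $s$ is bounded in case (P). Second, there is $f\in L^4(\Omega_U;\R^3)$ such that
\[
\int_Us\cdot\cE v\,dx'=\int_{\Omega_U}f\cdot v\,dx\qquad\text{for every smooth macroscopic }v\in V(U).
\]
We then say that $s$ \emph{balances} $f$. In case (P) these are the membrane and bending equilibrium equations.

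\subsection{Definition of quasistatic evolutions}
The \emph{data} are Lipschitz maps $w:[0,T]\to H^1(\Omega;\R^3)$ and $f:[0,T]\to L^4(\Omega;\R^3)$ which vanish at $t=0$. In case (P), $w(t)$ is of Kirchhoff--Love form. The displacement $w$ is prescribed on the whole boundary in case (B), and on the lateral boundary in case (P). By rate independence, absolutely continuous data reduce to Lipschitz ones.

\begin{definition}\label{def:n}
An \emph{$n$-quasistatic evolution} is an absolutely continuous map $(u_n,\sigma_n)$ from $[0,T]$ into $L^{4/3}(\Omega;\R^3)\times L^2(\Omega;\M)$ which vanishes at $t=0$ and satisfies the following conditions.
\begin{enumerate}[label=(qs\arabic*)$_n$,leftmargin=4em]
\item For every $t$, the stress $\sigma_n(t)$ belongs to $\cC_n(t):=\{\tau\in\cK_n:-\dv_n\tau=f(t)\}$.
\item For a.e.\ $t$ and every $\tau\in\cK_n$,
\[
\int_\Omega(E\dot w-\A_n\dot\sigma_n):(\tau-\sigma_n)\,dx-\int_\Omega(\dot u_n-\dot w)\cdot\dv_n(\tau-\sigma_n)\,dx\le0 .
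\]
\end{enumerate}
\end{definition}

Condition (qs2)$_n$ is Hill's principle $\int\dot p_n:(\tau-\sigma_n)\le0$ after an integration by parts, as in \cite{Joh,Su81}. It requires no regularity of interfaces. The energetic solutions used in \cite{FG14,BDV1} satisfy both conditions; see \cite[Section 3]{FG12}, and \cite[Section 6]{DDM} for homogeneous materials. Nonzero initial stresses are discussed in Remark \ref{rem:init}.

\section{Compactness results}\label{compactness}

\subsection{Displacements and correctors}
We use the pair of dual norms
\[
\|\xi\|_X:=\|\xi_{\dev}\|_1+\|\tr\xi\|_2,\qquad \|\chi\|_Y:=\max\big\{\|\chi_{\dev}\|_\infty,\tfrac13\|\tr\chi\|_2\big\}.
\]
For $f\in L^4(\Omega;\R^3)$ and $z\in L^{4/3}(\Omega;\R^3)$ we set
\[
|f|_n^*:=\sup\Big\{\int f\cdot v:\ v\in V,\ \|E_nv\|_X\le1\Big\},\qquad |z|_n:=\sup\Big\{\int f\cdot z:\ |f|^*_n\le1\Big\}.
\]
Since $|Ev|\le|E_nv|$, the Poincar\'e--Korn inequality gives $|f|_n^*\le C\|f\|_4$ and $\|z\|_{4/3}\le C|z|_n$. By the bipolar theorem, for every $c>0$,
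\begin{equation}\label{bipolar}
|z|_n\le c\quad\Longleftrightarrow\quad z\text{ belongs to the $L^{4/3}$-closure of }\{v\in V:\|E_nv\|_X\le c\}.
\end{equation}

\begin{lemma}\label{comp}
\begin{enumerate}[label=(\alph*)]
\item If $v_n$ and $E_nv_n$ are bounded in $L^1_{\rm loc}(\Omega_{\R^d})$, then a subsequence of $v_n$ converges in $L^{4/3}_{\rm loc}$ to a macroscopic displacement.
\item If $|z_n|_n\le c$, then a subsequence of $z_n$ converges in $L^{4/3}(\Omega)$ to some $z\in\cZ$ with $\|z\|_{\cZ}\le Cc$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), the sequence is locally bounded in $BD$, and in case (P) we have $(Ev_n)_{i3}\to0$ in $L^1_{\rm loc}$. For (b), use \eqref{bipolar} to approximate $z_n$ within $1/n$ by an element of $V$. Then apply (a) and the lower semicontinuity of the norm.
\end{proof}

\begin{lemma}\label{corr}
\begin{enumerate}[label=(\alph*)]
\item For every $f\in L^4(\Omega;\R^3)$ there is $\chi$ with $-\dv_n\chi=f$ and $\|\chi\|_Y=|f|^*_n$.
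\item If $f_n$ is bounded in $L^4$ and each of its weak cluster points annihilates $\cZ$, then $|f_n|^*_n\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), extend the functional $E_nv\mapsto\int f\cdot v$ by the Hahn--Banach theorem, preserving its norm with respect to $\|\cdot\|_X$. For (b), apply Lemma \ref{comp}(b) to fields which almost attain $|f_n|_n^*$.
\end{proof}

\subsection{Stresses}
The yield condition does not bound the pressure. The next estimate controls it uniformly in the thickness.

\begin{lemma}\label{press}
Let $\tau\in L^2(\Omega;\M)$ satisfy $\tau_{\dev}\in L^4$ and $\dv_n\tau\in L^4$. In case (B), assume that $\int\tr\tau=0$. Then
\[
\|\tau\|_4\le C\big(\|\tau_{\dev}\|_4+\|\dv_n\tau\|_4\big).
\]
\end{lemma}

\begin{proof}
Let $g\in L^2(\Omega)$, with zero mean in case (B). We claim that there is $v\in V$ with $\tr E_nv=g$ and $\|E_nv\|_{4/3}\le C\|g\|_{4/3}$. The lemma then follows by duality from the Poincar\'e--Korn inequality and the identity
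\[
\tfrac13\int g\tr\tau=-\int v\cdot\dv_n\tau-\int\tau_{\dev}:E_nv .
\]
In case (B) the claim is recalled in Subsection \ref{aux}. In case (P) we work on $\omega\times hI$, $h=h_n$, where $\tr E_n$ becomes the divergence. Since $\omega$ is Lipschitz, it is a union of open sets $\omega_j$ with bounded overlap, each of diameter at most $Ch$ and star-shaped with respect to a disc of radius $h/C$. Write $g=\sum_jg_j$, where the $g_j$ live on disjoint subsets of the cylinders $\omega_j\times hI$. Extend $g_j$ oddly across the upper face. It then has zero mean on $\omega_j\times(-\frac h2,\frac{3h}2)$, where Bogovski\u\i's estimate holds with a constant independent of $j$ and $h$. The sum of the resulting fields, restricted to $\omega\times hI$, proves the claim.
\end{proof}

In particular, adding a constant pressure if necessary, we see that $\cK_n\subset L^4$.

\begin{definition}
A sequence $\tau_n$ is \emph{equilibrated on $U$} if $\|\tau_n\|_4$, $\|(\tau_n)_{\dev}\|_\infty$ and $\|\dv_n\tau_n\|_4$, computed on $\Omega_U$, are bounded. If moreover $U\subset\omega$ and each $\tau_n$ is plastically admissible, we call it a \emph{test sequence on $U$}, and we extend it by zero to $\Omega$. The index may range over any infinite subset of $\N$.
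\end{definition}

\begin{lemma}\label{limstress}
If $\tau_n$ is equilibrated on $U$ and $\cM\tau_n\weak s$, then $s$ is a macroscopic stress on $U$. It balances every weak cluster point of $-\dv_n\tau_n$.
\end{lemma}

\begin{proof}
The balance follows by testing with macroscopic displacements. It remains to show that $s$ is bounded in case (P). Let $\tau$ be a weak cluster point of $\tau_n$. Testing with $h_n^2\varphi e_3\in V(U)$, we obtain $\int\tau_{33}\,\partial_3\varphi=0$. Since $\varphi$ need not vanish on the faces, $\tau_{33}=0$. Hence $\tr\tau=-3(\tau_{\dev})_{33}$ is bounded.
\end{proof}

\subsection{Stress-strain duality}
Let $\phi\in C_c^\infty(\R^d)$ and let $v$ be a macroscopic displacement. We define a macroscopic displacement $\phi\star v$ and a remainder $\cR_\phi v$ by
\begin{align*}
&\text{(B)}\quad \phi\star v:=\phi v,&&\cR_\phi v:=\nabla\phi\odot v,\\
&\text{(P)}\quad \phi\star v:=\phi v-x_3v_3(\nabla\phi,0),&&\cR_\phi v:=\big(\nabla\phi\odot\bar v,\ 2\nabla\phi\odot\nabla v_3+v_3D^2\phi\big).
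\end{align*}
Then $\cE(\phi\star v)=\phi\,\cE v+\cR_\phi v$. If $s$ is a macroscopic stress on $U$ which balances $f$, we set, following \cite{KT,Dem},
\begin{equation}\label{pairing}
\langle[s:\cE v],\phi\rangle:=\int_{\Omega_U}f\cdot(\phi\star v)\,dx-\int_Us\cdot\cR_\phi v\,dx'.
\end{equation}
This is used in the \emph{interior case}, where $\phi\in C_c^\infty(U)$, and in the \emph{global case}, where $U=\omega$, $v\in\cZ$ and $\phi$ is arbitrary. In case (P), the functions $\bar v$, $v_3$ and $\nabla v_3$ are moments of $v$ in $x_3$. Therefore, in both geometries, \eqref{pairing} has the form $\int g\cdot v$ with $g\in L^4$ independent of $v$.

\begin{lemma}\label{dual}
The pairing \eqref{pairing} does not depend on the choice of $f$. For $z\in\cZ$, the distribution $[s:\cE z]$ is a measure, on $U$ in the interior case and on $\overline\omega$ in the global case, and $[s:\cE z]^a=s\cdot\cE^az$. In the global case,
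\begin{equation}\label{mass}
[s:\cE z](\overline\omega)=\int_\Omega f\cdot z\,dx .
\end{equation}
\end{lemma}

\begin{proof}
By a partition of unity, we may suppose that $\phi$ is supported in a ball with an inward mollifier. Let $v_\epsilon:=\eta_\epsilon*v$, the convolution being taken in $x'$. Then $\phi\star v_\epsilon\in V(U)$, so that
\[
\langle[s:\cE v],\phi\rangle=\lim_{\epsilon\to0}\int_U\phi\,s\cdot\cE v_\epsilon\,dx' .
\]
This does not involve $f$. Now let $v=z\in\cZ$. The contribution of $\eta_\epsilon*\cE^az$ tends to $\int\phi\,s\cdot\cE^az$; in case (B) we use here that $\tr\cE^az\in L^2$. The contribution of $\eta_\epsilon*\cE^sz$ is bounded in the limit by $C\int|\phi|\,d|\cE^sz|$; in case (B) we use that $\cE^sz$ is deviatoric. Hence $|[s:\cE z]-s\cdot\cE^az\,dx'|\le C|\cE^sz|$. Finally, \eqref{mass} follows by taking $\phi=1$ near $\overline\omega$.
\end{proof}

\subsection{A div--curl lemma}

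\begin{proposition}\label{divcurl}
Let $\tau_n$ be equilibrated on $U$, with $\cM\tau_n\weak s$. Let $v_n\in H^1_{\rm loc}(\Omega_{\R^d};\R^3)$ converge to $v$ in $L^{4/3}_{\rm loc}$, with $E_nv_n$ bounded in $L^1_{\rm loc}$. Assume either that $\phi\in C_c^\infty(U)$, or that $U=\omega$, $v_n\in V$, $\|E_nv_n\|_X\le C$ and $\phi\in C_c^\infty(\R^d)$. Then
\[
\int_{\Omega_U}\phi\,\tau_n:E_nv_n\,dx\to\langle[s:\cE v],\phi\rangle .
\]
\end{proposition}

\begin{proof}
By Lemmas \ref{limstress} and \ref{dual}, we may assume that $f_n:=-\dv_n\tau_n\weak f$ in $L^4$. In case (B), the claim follows by testing the equation for $\tau_n$ with $\phi v_n$.

In case (P) this test field would produce a term of order $1/h$, where $h=h_n$, and we have to correct it. We may suppose that $\phi$ is supported in a ball with an inward mollifier. All norms below are taken on fixed bounded sets. Let $p(x_3):=6(\frac14-x_3^2)$, which has integral one on $I$ and vanishes on $\partial I$, and set
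\[
m_n:=\langle p\,v_{n,3}\rangle_I,\qquad \psi_n:=\eta_{\epsilon}*m_n,\qquad \epsilon:=h^{3/2}.
\]
For $i=1,2$ we have $\partial_iv_{n,3}=2h(E_nv_n)_{i3}-\partial_3v_{n,i}$. An integration by parts in $x_3$ gives
\[
\partial_im_n=2h\,\langle p\,(E_nv_n)_{i3}\rangle_I-12\,\langle x_3v_{n,i}\rangle_I .
\]
The last term converges to $\partial_iv_3$ in $L^{4/3}$. The first one is $O(h)$ in $L^1$. By Young's inequality, its mollification is $O(h\epsilon^{-1/2})=O(h^{1/4})$ in $L^{4/3}$. Therefore
\begin{equation}\label{psi1}
\psi_n\to v_3\quad\text{in }W^{1,4/3}.
\end{equation}
Moreover,
\begin{equation}\label{psi2}
\|v_{n,3}-\psi_n\|_1\le\|\partial_3v_{n,3}\|_1+C\epsilon\|\nabla m_n\|_1\le C(h^2+h^{3/2}).
\end{equation}
The field $\tilde v_n:=\phi v_n-x_3\psi_n(\nabla\phi,0)$ is an admissible test field. In the global case, this is because the mollifier is inward. It converges to $\phi\star v$ in $L^{4/3}$. The matrix $Q_n:=E_n\tilde v_n-\phi E_nv_n$ has $(Q_n)_{33}=0$. Its upper $2\times2$ block is
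\[
\nabla\phi\odot(v_{n,1},v_{n,2})-x_3\big(\nabla\phi\odot\nabla\psi_n+\psi_nD^2\phi\big),
\]
which by \eqref{psi1} converges in $L^{4/3}$ to the corresponding block of $\iota\cR_\phi v$. Its remaining entries are
\[
(Q_n)_{i3}=\frac{1}{2h}(v_{n,3}-\psi_n)\,\partial_i\phi,\qquad i=1,2 .
\]
They tend to zero in $L^1$ by \eqref{psi2}. They are paired with off-diagonal entries of $\tau_n$, which are bounded in $L^\infty$. We conclude by passing to the limit in $\int\phi\,\tau_n:E_nv_n=\int f_n\cdot\tilde v_n-\int\tau_n:Q_n$.
\end{proof}

Let $U\subset\omega$, and let $\phi$ be as in the proposition. If $\tau$ and $\dv_n\tau$ belong to $L^4(\Omega_U)$, then $\dv_n(\phi\tau)\in L^4(\Omega)$, although with no uniform bound. We can thus define
\[
b_n^\phi(\tau,z):=-\int_\Omega z\cdot\dv_n(\phi\tau)\,dx\qquad\text{for }z\in L^{4/3}(\Omega;\R^3).
\]
For $z\in V$ this equals $\int\phi\,\tau:E_nz$. If $|z_n|_n\le C$, then by \eqref{bipolar} we can approximate $z_n$ by an element of $V$ so closely that $b_n^\phi(\tau_n,z_n)$ changes by less than $1/n$. Hence, for $\tau_n$ as in Proposition \ref{divcurl},
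\begin{equation}\label{divcurl2}
|z_n|_n\le C,\quad z_n\to z\text{ in }L^{4/3}\qquad\Longrightarrow\qquad b_n^\phi(\tau_n,z_n)\to\langle[s:\cE z],\phi\rangle .
\end{equation}

\section{Effective statics}\label{statics}

In this section we choose the subsequence and construct the effective material. The data $w$ and $f$ play no role in the construction.

\subsection{Admissible macroscopic stresses}\label{sub:Keff}
For $j\in\N$, consider the sets
\[
\{\cM\tau:\ \tau\in\cK_n,\ \|\tau\|_4+\|\dv_n\tau\|_4\le j\}.
\]
They lie in a ball of $L^4(\omega;\E)$, on which the weak topology is compact and metrizable. By Blaschke's selection theorem and a diagonal argument, along a subsequence their closures converge in the Hausdorff sense to sets $\cK^j$, for every $j$. We define
\[
\Keff:=\bigcup_j\cK^j .
\]
Every element of $\Keff$ is the weak limit of the resultants of a test sequence on $\omega$ indexed by the whole subsequence. Conversely, every weak cluster point of the resultants of a test sequence on $\omega$ belongs to $\Keff$. By Lemma \ref{limstress}, $\Keff$ consists of macroscopic stresses. Its definition does not involve $\A_n$.

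\begin{definition}
The load $f$ is \emph{subcritical} if for every $t\in[0,T]$ there is $\lambda>1$ such that $\lambda f(t)$ is balanced by an element of $\Keff$.
\end{definition}

The load $f=0$ is always subcritical. The next proposition shows that $\Keff$ is a local convex constraint, and that it determines the limit of the collapse loads.

\begin{proposition}\label{safe}
\begin{enumerate}[label=(\alph*)]
\item If $s_1,\dots,s_k\in\Keff$ and $\phi_1,\dots,\phi_k$ is a smooth partition of unity near $\overline\omega$, then $\sum_i\phi_is_i\in\Keff$.
\item Let $f$ be subcritical. There is $\kappa>0$ such that, for all large $n$ and all $t$, there is $\theta\in\cC_n(t)$ with $\|\theta\|_4\le C$ and $\theta_{\dev}+B_\kappa\subset K_n$ a.e.
\item If $f(t)$ is not balanced by any element of $\Keff$, then $\cC_n(t)$ is empty for all large $n$.
\end{enumerate}
\end{proposition}

\begin{proof}
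(a) Let $\tau_n^i$ be test sequences with $\cM\tau^i_n\weak s_i$, and set $\tau_n:=\sum_i\phi_i\tau_n^i\in\cK_n$. Choose $g\in L^4$ such that $\int g\cdot z=\sum_i\langle[s_i:\cE z],\phi_i\rangle$ for all $z\in\cZ$. Lemma \ref{comp} and Proposition \ref{divcurl} give $a_n:=|g+\dv_n\tau_n|_n^*\to0$. By Lemma \ref{corr}(a) there is $\chi_n$ with $\|\chi_n\|_Y=a_n$ and $-\dv_n(\tau_n+\chi_n)=g$. By \eqref{bounds} and Lemma \ref{press}, the fields $(\tau_n+\chi_n)/(1+a_n/r)$ form a test sequence. Their resultants converge weakly to $\sum_i\phi_is_i$.

(b) Fix $t_0$. Let $\tau_n$ be a test sequence whose resultants converge to a stress balancing $\lambda f(t_0)$. By Lemma \ref{limstress} and \eqref{mass}, the weak cluster points of $\lambda f(t_0)+\dv_n\tau_n$ annihilate $\cZ$. Set $\kappa:=\frac r2(1-\lambda^{-1})$. By Lemma \ref{corr}(b),
\[
|f(t)+\lambda^{-1}\dv_n\tau_n|_n^*\le\kappa
\]
for $n$ large and $t$ in a neighbourhood of $t_0$. Let $\chi$ be the corresponding field from Lemma \ref{corr}(a), and set $\theta:=\lambda^{-1}\tau_n+\chi$. Then $-\dv_n\theta=f(t)$ and
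\[
\theta_{\dev}+B_\kappa\subset\lambda^{-1}K_n+(1-\lambda^{-1})B_r\subset K_n .
\]
The $L^4$ bound follows from Lemma \ref{press}. Finitely many such neighbourhoods cover $[0,T]$.

(c) Suppose that $\tau_n\in\cC_n(t)$ for infinitely many $n$. By Lemma \ref{press} these fields form a test sequence, after subtraction of constant pressures in case (B). A cluster point of their resultants belongs to $\Keff$ and balances $f(t)$.
\end{proof}

\subsection{A maximal family of oscillating stresses}
Consider a countable family of sequences, each bounded in $L^4(\Omega;\M)$. We say that it is \emph{resolved} along a set of indices if, for any two members $\xi$ and $\zeta$, the limit
\[
G(\xi,\zeta):=\lim_n\,\langle\A_n\xi_n:\zeta_n\rangle_I
\]
exists weakly in $L^2(\omega)$. Every countable family is resolved along a subsequence. We write $G(\xi):=G(\xi,\xi)\ge0$.

We start from the sequences $(\C_n\iota e_i)_n$, where $e_i$ ranges over a basis of $\E$, and from test sequences $\tau^k$ on $U_k:=\omega$, indexed by the integers $k\le0$. We take $\tau^0=0$. We choose the others so that, for every $j$, a weakly dense subset of $\cK^j$ consists of limits of resultants of sequences $\tau^k$ with $\|\tau_n^k\|_4+\|\dv_n\tau^k_n\|_4\le j$.

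\begin{proposition}\label{sat}
There are a subsequence and test sequences $\tau^k$ on open sets $U_k$, $k\ge1$, with the following properties. The family $\cF$ of all rational linear combinations of the sequences $\C_n\iota e_i$ and $\tau^k$, $k\in\Z$, is resolved. If $\sigma$ is any test sequence such that $\cF\cup\{\sigma\}$ is resolved along a further subsequence, then
\begin{equation}\label{satineq}
\inf_{k\in\Z}G(\zeta-\tau^k)\le G(\zeta-\sigma)\quad\text{a.e.\ in }\omega,\text{ for every }\zeta\in\cF.
\end{equation}
\end{proposition}

\begin{proof}
List the formal rational combinations as $\zeta^0,\zeta^1,\dots$, in such a way that each occurs infinitely often and $\zeta^j$ involves $\tau^k$ only for $k\le j$. Let $N_0$ be an infinite set of indices along which the initial family is resolved.

Suppose that $N_j$ and the $\tau^k$ with $k\le j$ have been chosen. Consider all pairs $(N,\sigma)$, where $N\subset N_j$ is infinite and $\sigma$ is a test sequence which is resolved along $N$ together with the sequences already chosen. Let $(N_{j+1},\tau^{j+1})$ be a pair which minimizes
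\[
\int_\omega\min\Big\{\inf_{k\le j}G(\zeta^j-\tau^k),\ G(\zeta^j-\sigma)\Big\}\,dx'
\]
up to an error $2^{-j}$. Take the diagonal subsequence, and set $\tau_n^k:=0$ for the finitely many indices at which it is undefined.

Let $\sigma$ and $\zeta$ be as in the statement, and set $q_j:=\inf_{k\le j}G(\zeta-\tau^k)$. After discarding finitely many terms, $\sigma$ is a competitor at every stage. For the infinitely many $j$ with $\zeta^j=\zeta$, we therefore have
\[
\int_\omega q_{j+1}\le\int_\omega\min\{q_j,G(\zeta-\sigma)\}+2^{-j}.
\]
The functions $q_j$ are dominated by $G(\zeta)$ and decrease to the left-hand side $q$ of \eqref{satineq}. Hence $\int q\le\int\min\{q,G(\zeta-\sigma)\}$, which proves \eqref{satineq}.
\end{proof}

From now on we work along this subsequence.

\subsection{The effective law}\label{sub:law}
For a.e.\ $x'$, the form $G(\cdot,\cdot)(x')$ is positive semidefinite on $\cF$. The Gram--Schmidt procedure, applied to the generators of $\cF$, gives measurable maps $[\zeta]:\omega\to\ell^2$ which depend linearly on $\zeta\in\cF$ and satisfy
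\[
\langle[\zeta],[\zeta']\rangle=G(\zeta,\zeta')\quad\text{a.e.}
\]
Let $\sH(x')$ be the closure of $\{[\zeta](x'):\zeta\in\cF\}$, and let $\Theta^k:=[\tau^k]$. Note that $\Theta^k=0$ a.e.\ outside $U_k$.

\begin{definition}
The \emph{effective law} at $x'$ is the sweeping law in $\ell^2$ given by
\[
\sK(x'):=\overline{\rm conv}\,\{\Theta^k(x'):k\in\Z\},\qquad J(x')e_i:=[\C_n\iota e_i](x').
\]
Its hysteresis operator is denoted by $\cS_{x'}$.
\end{definition}

By \eqref{bounds}, $J$ is bounded. Now let $\sigma$ be bounded in $L^4$ and resolved together with $\cF$ along a subsequence. By the Cauchy--Schwarz inequality for $G$ and the Riesz theorem, there is a unique measurable map $[\sigma]$, with $[\sigma](x')\in\sH(x')$, such that $\langle[\sigma],[\zeta]\rangle=G(\sigma,\zeta)$ for every $\zeta\in\cF$. It depends linearly on $\sigma$, and the \emph{defect} $\delta_\sigma:=G(\sigma)-|[\sigma]|^2$ is nonnegative. From the definitions,
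\begin{equation}\label{repr}
G(\sigma-\zeta)=|[\sigma]-[\zeta]|^2+\delta_\sigma,\qquad \cM\sigma_n\weak J^*[\sigma],\qquad \|[\sigma]\|_2\le C\liminf_n\|\sigma_n\|_2 .
\end{equation}
If $\sigma$ is a test sequence, then \eqref{satineq} gives $\dist^2([\zeta],\sK)\le|[\zeta]-[\sigma]|^2+\delta_\sigma$ a.e., for every $\zeta\in\cF$. Lemma \ref{hilbert}, applied in $\sH(x')$, yields
\begin{equation}\label{inK}
[\sigma](x')\in\sK(x')\quad\text{for a.e.\ }x'\in\omega\text{ and every such test sequence }\sigma .
\end{equation}

\section{Effective quasistatic evolutions}\label{dynamics}

\subsection{Existence and uniform estimates}

\begin{proposition}\label{exist}
Let $f$ be subcritical. For all large $n$ there exists an $n$-quasistatic evolution. Every such evolution satisfies, with $z_n:=u_n-w$,
\begin{equation}\label{apriori}
\|\sigma_n(t)\|_4+\|\dot\sigma_n(t)\|_2+|\dot z_n(t)|_n\le C\qquad\text{for a.e.\ }t .
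\end{equation}
\end{proposition}

\begin{proof}
\step{1}{A distance estimate} We claim that
\begin{equation}\label{penalty}
\dist_{L^2}(\tau,\cC_n(t))\le C\|f(t)+\dv_n\tau\|_4\qquad\text{for every }\tau\in\cK_n .
\end{equation}
Let $g:=f(t)+\dv_n\tau\ne0$. Take $\chi$ with $-\dv_n\chi=g$ and $a:=\|\chi\|_Y\le C\|g\|_4$, and take $\theta$ from Proposition \ref{safe}(b). In case (B), add a constant pressure to $\theta$ so that $\int\tr(\theta-\tau)=0$. By Lemma \ref{press}, $\|\theta-\tau\|_2\le C(1+\|g\|_4)$. The field
\[
\tau':=\frac{\kappa}{\kappa+a}\,\tau+\frac{a}{\kappa+a}\Big(\theta+\frac\kappa a\chi\Big)
\]
belongs to $\cC_n(t)$, and
\[
\|\tau'-\tau\|_2\le Ca+\min\{1,a/\kappa\}\,\|\theta-\tau\|_2\le C\|g\|_4 .
\]

\step{2}{The stress} By \eqref{penalty}, the sets $\cC_n(t)$ are Lipschitz in $t$, uniformly in $n$. We apply Theorem \ref{moreau} in $L^2(\Omega;\M)$ with the scalar product $\int\A_n\xi:\xi'$ and the source $\C_nE\dot w$. It gives a unique $\sigma_n$ with $\sigma_n(0)=0$ and $\sigma_n(t)\in\cC_n(t)$ such that $\xi_n:=E\dot w-\A_n\dot\sigma_n$ satisfies
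\begin{equation}\label{sweep}
\int_\Omega\xi_n:(\tau-\sigma_n)\,dx\le0\qquad\text{for every }\tau\in\cC_n(t).
\end{equation}
Moreover $\|\dot\sigma_n\|_2\le C$, and Lemma \ref{press} gives $\|\sigma_n\|_4\le C$. Since (qs2)$_n$ implies \eqref{sweep}, this is the stress of every $n$-quasistatic evolution.

\step{3}{The velocity} By \eqref{penalty} and \eqref{sweep},
\[
\int_\Omega\xi_n:(\tau-\sigma_n)\,dx\le C\|\dv_n(\tau-\sigma_n)\|_4\qquad\text{for every }\tau\in\cK_n .
\]
Let $\tau$ range over the $\cK_n$-valued maps in $L^1(0,T;L^2)$ with $\dv_n\tau\in L^1(0,T;L^4)$. The pairs
\[
\Big(\dv_n(\tau-\sigma_n),\ \int_0^T\!\!\int_\Omega\xi_n:(\tau-\sigma_n)\Big)\in L^1(0,T;L^4)\times\R
\]
form a convex set which contains the origin and misses the open cone $\{(g,a):a>C\|g\|\}$. A separating hyperplane is the graph of a continuous linear functional. Hence there is $v\in L^\infty(0,T;L^{4/3})$ with
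\[
\int_0^T\!\!\int_\Omega\big(\xi_n:(\tau-\sigma_n)-v\cdot\dv_n(\tau-\sigma_n)\big)\le0 .
\]
Take $\tau$ constant on a time interval and equal to $\sigma_n$ elsewhere. Since $\cK_n$ is separable for the graph norm of $\dv_n$, we obtain (qs2)$_n$ with $u_n(t):=w(t)+\int_0^tv$.

Finally, consider any evolution. Test (qs2)$_n$ with $\theta+\chi$, where $\theta$ is given by Proposition \ref{safe}(b), $\|\chi\|_Y\le\kappa$ and $\dv_n\chi\in L^4$. This gives
\[
-\int_\Omega\dot z_n\cdot\dv_n\chi\,dx\le\|\xi_n\|_2\,\|\theta+\chi-\sigma_n\|_2\le C .
\]
By Lemma \ref{corr}(a), $|\dot z_n|_n\le C/\kappa$.
\end{proof}

\subsection{The limit problem}
If $u=w+z$ with $z\in\cZ$, we write $\cE^au:=\cE w+\cE^az$. The singular parts in \eqref{intro} are to be understood as those associated with $z$, so that they include slip on $\partial\omega$.

\begin{definition}
An \emph{effective quasistatic evolution} is a pair $(u,\Sigma)$, vanishing at $t=0$, such that $z:=u-w$ is Lipschitz from $[0,T]$ into $\cZ$, $\Sigma$ is Lipschitz from $[0,T]$ into $L^2(\omega;\ell^2)$, and the following conditions hold with $s:=J^*\Sigma$.
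\begin{enumerate}[label=(qs\arabic*)$^{\rm eff}$,leftmargin=4.5em]
\item For every $t$, the stress $s(t)$ belongs to $\Keff$ and balances $f(t)$, and $\Sigma(t,x')\in\sK(x')$ for a.e.\ $x'$.
\item For a.e.\ $t$ and a.e.\ $x'$, we have $J\cE^a\dot u-\dot\Sigma\in N_{\sK(x')}(\Sigma)$.
\item For a.e.\ $t$ and every $\hat s\in\Keff$, we have $[\hat s:\cE\dot z]^s\le[s:\cE\dot z]^s$ as measures on $\overline\omega$.
\end{enumerate}
\end{definition}

Here $\dot z$ is the derivative in $L^{4/3}$. It exists and belongs to $\cZ$ for a.e.\ $t$. In terms of the hysteresis operator, (qs2)$^{\rm eff}$ reads
\[
s(\cdot,x')=\cS_{x'}\Big[\int_0^{\,\cdot}\cE^a\dot u(t,x')\,dt\Big]\qquad\text{for a.e.\ }x'\in\omega .
\]

We can now state the main result.

\begin{theorem}\label{main}
Let $(\A_n,K_n)$ be any sequence of materials satisfying \eqref{bounds}, in case {\rm(B)} or {\rm(P)}. There exist a subsequence, a measurable field of sweeping laws $(\ell^2,\sK(x'),J(x'))$, and a convex set $\Keff$ of macroscopic stresses, such that the following holds for all data $(w,f)$ with $f$ subcritical.
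\begin{enumerate}[label=(\roman*)]
\item There exists an effective quasistatic evolution, and all such evolutions have the same $\Sigma$.
\item For all large $n$ there exist $n$-quasistatic evolutions $(u_n,\sigma_n)$. For any choice of them and every $t\in[0,T]$,
\[
\cM\sigma_n(t)\weak J^*\Sigma(t)\ \text{ in }L^4(\omega;\E),\qquad \langle\A_n\sigma_n(t):\sigma_n(t)\rangle_I\weak|\Sigma(t)|^2\ \text{ in }L^2(\omega).
\]
\item The sequence $u_n$ is precompact in $C([0,T];L^{4/3}(\Omega;\R^3))$. For each of its cluster points $u$, the pair $(u,\Sigma)$ is an effective quasistatic evolution.
\end{enumerate}
\end{theorem}

\begin{proof}
We use the subsequence and the objects of Section \ref{statics}. The evolutions $(u_n,\sigma_n)$ exist by Proposition \ref{exist}.

\step{1}{Compactness} By \eqref{apriori}, Lemma \ref{comp}(b) and the Arzel\`a--Ascoli theorem, every subsequence has a further one along which $z_n\to z$ in $C([0,T];L^{4/3})$, with $z$ Lipschitz into $\cZ$. We set $u:=w+z$. We may also assume that the test sequences $\sigma(t):=(\sigma_n(t))_n$, for rational $t$, are resolved together with $\cF$. By \eqref{apriori}, the same is then true for all $t$. Set
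\[
\Sigma(t):=[\sigma(t)],\qquad \delta(t):=\delta_{\sigma(t)},\qquad s(t):=J^*\Sigma(t).
\]
By \eqref{repr}, $\Sigma$ is Lipschitz into $L^2(\omega;\ell^2)$ and $\cM\sigma_n(t)\weak s(t)$. Condition (qs1)$^{\rm eff}$ follows from \eqref{inK}, Lemma \ref{limstress} and the definition of $\Keff$.

The stresses $\sigma_n$ are Lipschitz in $L^2$ and bounded in $L^4$. The same holds for $\Sigma$, because $|\Sigma|^2\le G(\sigma)$. By H\"older's inequality, $\delta=G(\sigma)-|\Sigma|^2$ is Lipschitz into $L^{4/3}(\omega)$. Moreover $\delta\ge0$ and $\delta(0)=0$. Call $t<T$ \emph{regular} if $w$, $z$, $\Sigma$ and $\delta$ are differentiable at $t$. Almost every time is regular.

\step{2}{A localized inequality} Fix $k\in\Z$ and write $\tau_n:=\tau_n^k$ and $s^k:=J^*\Theta^k$. Let $0\le\phi\le1$, with $\phi\in C_c^\infty(U_k)$, or with $\phi\in C_c^\infty(\R^d)$ if $U_k=\omega$. We claim that, at every regular time,
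\begin{equation}\label{local}
\int_\omega\phi\Big(\langle\dot\Sigma,\Sigma-\Theta^k\rangle+\tfrac12\dot\delta\Big)dx'\le\int_\omega\phi\,(s-s^k)\cdot\cE\dot w\,dx'+\langle[(s-s^k):\cE\dot z],\phi\rangle .
\end{equation}
The field $\sigma_n+\phi(\tau_n-\sigma_n)$ belongs to $\cK_n$. Inserting it in (qs2)$_n$, we find
\[
\frac12\frac{d}{dt}\int_\Omega\phi\,\A_n(\sigma_n-\tau_n):(\sigma_n-\tau_n)\le\int_\Omega\phi\,(\sigma_n-\tau_n):E\dot w+b_n^\phi(\sigma_n-\tau_n,\dot z_n).
\]
We integrate from a regular time $t$ to $t'>t$, and we replace $\sigma_n$ by $\sigma_n(t)$ on the right-hand side. By \eqref{apriori}, the error is at most $C(t'-t)\big(t'-t+\varpi_n(t')\big)$, where
\[
\varpi_n(t'):=\sup\big\{|b_n^\phi(\sigma_n(t'')-\sigma_n(t),v)|:\ t\le t''\le t',\ |v|_n\le1\big\}.
\]
The function $\varpi(t'):=\limsup_n\varpi_n(t')$ tends to zero as $t'\downarrow t$. Otherwise there would be $n_i\to\infty$, $t_i\to t$ and $v_i$ with $|v_i|_{n_i}\le1$ for which $b_{n_i}^\phi(\sigma_{n_i}(t_i)-\sigma_{n_i}(t),v_i)$ stays away from zero. These differences of stresses are equilibrated on $\omega$ and tend to zero in $L^2$. This contradicts Lemma \ref{comp}(b) and \eqref{divcurl2}.

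Letting $n\to\infty$ and using \eqref{repr} and \eqref{divcurl2}, we obtain
\begin{multline*}
\frac12\Big[\int_\omega\phi\,\big(|\Sigma-\Theta^k|^2+\delta\big)\Big]_t^{t'}\le\int_\omega\phi\,(s(t)-s^k)\cdot\cE\big(w(t')-w(t)\big)\\
+\big\langle\big[(s(t)-s^k):\cE\big(z(t')-z(t)\big)\big],\phi\big\rangle+o(t'-t).
\end{multline*}
The pairing is continuous with respect to the $L^{4/3}$ norm of the displacement. Dividing by $t'-t$ and letting $t'\downarrow t$, we obtain \eqref{local}.

\step{3}{The hysteresis law} Fix a regular time. Then \eqref{local} is an inequality between measures. By Lemma \ref{dual}, its absolutely continuous part is
\begin{equation}\label{pointwise}
\langle\dot\Sigma-J\cE^a\dot u,\ \Sigma-\Theta\rangle+\tfrac12\dot\delta\le0
\end{equation}
a.e.\ in $U_k$, with $\Theta=\Theta^k$. Outside $U_k$ we have $\Theta^k=0=\Theta^0$, so the inequality holds there as well. It is affine and continuous in $\Theta$. Hence, for a.e.\ $x'$, it holds for every $\Theta\in\sK(x')$.

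We choose $\Theta=\Sigma(t,x')$ and find that $\dot\delta\le0$. Since $\delta\ge0$ and $\delta(0)=0$, we conclude that $\delta\equiv0$. This means that $G(\sigma(t))=|\Sigma(t)|^2$, which is the convergence of the energy densities. It also turns \eqref{pointwise} into (qs2)$^{\rm eff}$.

\step{4}{The slip law} Let $\hat s\in\cK^j$. By the choice of the $\tau^k$ with $k\le0$, there are indices $k_i\le0$ such that $s^{k_i}\weak\hat s$ in $L^4$. We can choose them so that $s^{k_i}$ balances a load of $L^4$ norm at most $j$, and $\|\Theta^{k_i}\|_2\le Cj$. Along a subsequence, these loads converge weakly to a load balanced by $\hat s$, and $\Theta^{k_i}\weak\Theta$ in $L^2(\omega;\ell^2)$. By \eqref{pairing}, we can pass to the limit in \eqref{local}. At every regular time,
\[
[(s-\hat s):\cE\dot z]\ge\big(\langle\dot\Sigma,\Sigma-\Theta\rangle-(s-\hat s)\cdot\cE\dot w\big)\,dx'\quad\text{on }\overline\omega .
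\]
The right-hand side is absolutely continuous. Taking singular parts gives (qs3)$^{\rm eff}$. Thus $(u,\Sigma)$ is an effective quasistatic evolution.

\step{5}{Uniqueness} Let $(u_1,\Sigma_1)$ and $(u_2,\Sigma_2)$ be effective quasistatic evolutions, and let $\mu:=[(s_1-s_2):\cE(\dot z_1-\dot z_2)]$. Testing each evolution with the other in (qs2)$^{\rm eff}$ and (qs3)$^{\rm eff}$, we obtain for a.e.\ $t$
\[
\mu^a\ge\langle\dot\Sigma_1-\dot\Sigma_2,\Sigma_1-\Sigma_2\rangle,\qquad\mu^s\ge0 .
\]
Since $s_1-s_2$ balances the zero load, \eqref{mass} gives $\mu(\overline\omega)=0$. Hence $\|\Sigma_1-\Sigma_2\|_2^2$ is nonincreasing, and $\Sigma_1=\Sigma_2$. Consequently, the convergences in (ii) hold without the extractions of Step 1.
\end{proof}

\begin{remark}
By Proposition \ref{safe}(c), the assumption on $f$ is sharp up to the borderline case. The extraction of a subsequence for $u_n$ is in the nature of the problem, because displacements are not unique even in homogeneous perfect plasticity \cite{Su81}.
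\end{remark}

\begin{remark}[Correctors and energy balance]
Since $\delta=0$, we have $G(\sigma(t)-\zeta)=|\Sigma(t)-[\zeta]|^2$ for all $\zeta\in\cF$. Therefore, for every $t$ and $\epsilon>0$, there are a finite Borel partition $\{F_i\}$ of $\omega$ and $\zeta^i\in\cF$ such that
\[
\limsup_n\Big\|\sigma_n(t)-\sum_i1_{F_i}\zeta^i_n\Big\|_2\le\epsilon .
\]
Moreover, setting $\dot P:=J\cE^a\dot u-\dot\Sigma$, we deduce from \eqref{mass} the energy balance
\[
\frac{d}{dt}\int_\omega\frac{|\Sigma|^2}2+\int_\omega\max_{\Theta\in\sK(x')}\langle\Theta,\dot P\rangle+\max_{\hat s\in\Keff}[\hat s:\cE\dot z]^s(\overline\omega)=\int_\omega s\cdot\cE\dot w+\int_\Omega f\cdot\dot z .
\]
\end{remark}

\begin{remark}[Initial stresses]\label{rem:init}
Suppose that $f(0)$ is arbitrary and that initial stresses $\sigma_n^0\in\cC_n(0)$, bounded in $L^2$, are prescribed. By Lemma \ref{press} they form a test sequence, which we can include among the $\tau^k$ with $k\le0$. Its defect is then zero. The theorem and its proof remain valid with $\sigma_n(0)=\sigma_n^0$ and $\Sigma(0)=[\sigma^0]$, displacements being measured from the initial state.
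\end{remark}

\section{Periodic approximation of the effective law}\label{periodic}

The state space of Section \ref{statics} depends on choices. We now give a formula for $\cS_{x'}$ which involves only the materials near $x'$.

\subsection{A cell without slip surfaces}
Let $\Gamma_0$ be the von Koch arc from $(0,0)$ to $(1,0)$. Its horizontal integer translates form a simple curve contained in $\R\times[0,\sqrt3/6]$. The vertical integer translates of this curve cut the plane into strips. We number them upwards, and let $\beta(a,b)\in\Z$ be the number of the strip containing $(a,b)$. Define
\[
\Phi(y):=\big(\beta(y_{i+1},y_i)\big)_{i=1,\dots,d},\qquad y_{d+1}:=y_1 .
\]
This map is defined and locally constant outside a closed set $\Gamma$, which is a locally finite union of isometric copies of $\Gamma_0\times\R^{d-2}$. The difference $\Phi(y)-y$ is bounded, and $\Phi(y+k)=\Phi(y)+k$ for $k\in\Z^d$. Hence
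\[
D:=\Phi^{-1}(0)
\]
is a bounded open set whose integer translates partition $\R^d\setminus\Gamma$. In particular, $D$ has measure one.

The $BV$ analogue of the next lemma is a well-known consequence of the coarea formula. In $BD$ we argue by blow-up.

\begin{lemma}\label{koch}
If $v\in BD_{\rm loc}(\R^d)$, then $|Ev|(\Gamma)=0$.
\end{lemma}

\begin{proof}
\step{1}{Rigidity} Let $\Gamma'$ be a finite union of cylinders over von Koch arcs which meet only at their endpoints. Let $v$ be a $BD$ function on an open set, with $Ev$ concentrated on $\Gamma'$. We claim that $Ev=0$.

The cylinders over the endpoints are $\mathcal H^{d-1}$-null and can be ignored. By the Schoenflies theorem, any other point of $\Gamma'$ has a neighbourhood $W$ which $\Gamma'$ divides into two connected open sets $W^\pm$. On these, $v$ equals rigid motions $q^\pm$. Suppose that $q:=q^+-q^-\ne0$. The zero set of $q$ is empty or is an affine space of codimension two. So there is a ball in $W$, centred on $\Gamma'$, in which $\xi\cdot q$ stays away from zero for all $\xi$ in some basis of $\R^d$. Since $\xi\cdot q$ is constant in the direction $\xi$, we have
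\[
Ev\,\xi\cdot\xi=(\xi\cdot q)\,\partial_\xi1_{W^+}.
\]
Hence $W^+$ has finite perimeter in this ball. This is false. Indeed, by self-similarity, for large $j$ the ball contains at least $c\,4^j3^{j(d-2)}$ disjoint balls of radius $c\,3^{-j}$, each meeting both $W^+$ and $W^-$ in a fixed fraction of its volume. The relative isoperimetric inequality bounds the perimeter from below by $c\,(4/3)^j$. Thus $q=0$, and $Ev=0$ in $W$.

\step{2}{Blow-up} Let $\mu:=|Ev|$, and suppose that $\mu(\Gamma_1)>0$, where $\Gamma_1:=\Gamma_0\times\R^{d-2}$. Choose $y\in\Gamma_1$ at which $\Gamma_1$ has $\mu$-density one, which is a Lebesgue point of $dEv/d\mu$ with value $\Xi$ of norm one, and at which $\liminf_{\rho\to0}\rho^{-d}\mu(B(y,\rho))>0$. These properties hold at $\mu$-a.e.\ point of $\Gamma_1$. The last one implies that, for infinitely many $j$,
\[
\mu(B(y,3^{1-j}))\le3^{d+1}\mu(B(y,3^{-j})).
\]
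For these $j$, let $v_j$ be the multiple of $v(y+3^{-j}\,\cdot)$ with $|Ev_j|(B(0,1))=1$. After subtraction of rigid motions, a subsequence converges weakly* in $BD(B(0,3))$ to some $v_\infty$. We have $Ev_\infty=\Xi\,\nu$, where $\nu$ is the weak* limit of $|Ev_j|$, and $\nu\neq0$.

The curve $3^j\Gamma_0$ consists of unit von Koch arcs built on edges of a triangular lattice. Up to translations, only finitely many configurations of these arcs can meet a ball of radius $3$. Along a subsequence the configuration is fixed and the translations converge. Therefore $\nu$ is concentrated on a set $\Gamma'$ as in Step 1, which is a contradiction.
\end{proof}

In case (P) the lemma applies to $\bar v$ and to $\nabla v_3$. Thus, in both cases,
\begin{equation}\label{noslip}
\cE v(D)=0\qquad\text{for every $\Z^d$-periodic macroscopic displacement }v .
\end{equation}
Indeed, $\cE v$ has total mass zero on the torus and does not charge $\Gamma$.

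\subsection{Convergence of the cell laws}
Let $x_0\in\omega$, and let $\rho$ be so small that the closure of $U:=x_0+\rho D$ lies in $\omega$. We restrict $(\A_n,K_n)$ to $\Omega_U$ and extend it $\rho\Z^d$-periodically in $x'$. The \emph{cell law} of this periodic composite is the following sweeping law, cf.\ \cite{Su87}.
\begin{itemize}
\item $\sH_n^\rho$ is the space of periodic $L^2_{\rm loc}$ stresses, with scalar product $\rho^{-d}\int_{\Omega_U}\A_n\xi:\xi'$.
\item $\sK_n^\rho$ is the set of plastically admissible $\tau\in\sH_n^\rho$ with $\int_{\Omega_U}\tau:E_nv=0$ for every periodic $v\in H^1_{\rm loc}$.
\item $J_n^\rho e:=\C_n\iota e$.
\end{itemize}
Its hysteresis operator $\cS_n^{x_0,\rho}$ gives the mean resultant produced by a history of mean strain. In case (P), $\sK_n^\rho$ is, after rescaling, the set $\cK_\gamma$ of \cite[Definition 5.1]{BDV1} for this composite, with $\gamma=h_n/\rho$.

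\begin{theorem}\label{thm:per}
The subsequence in Theorem \ref{main} can be chosen so that, for a.e.\ $x_0\in\omega$ and every Lipschitz $e:[0,T]\to\E$,
\[
\lim_{\rho\to0}\ \limsup_{n\to\infty}\ \max_{t\in[0,T]}\big|\cS_n^{x_0,\rho}[e](t)-\cS_{x_0}[e](t)\big|=0 .
\]
\end{theorem}

\begin{proof}
\step{1}{Choice of the point and of the scales} After a last extraction, the functions $\langle|\tau_n^k|^4+|\dv_n\tau_n^k|^4\rangle_I$, extended by zero outside $U_k$, converge weakly* to measures $\mu_k$. Let $x_0$ be a point at which every $\mu_k$ has finite upper density, and which is a Lebesgue point of the countably many functions $G(\zeta,\zeta')$, $\dist^2([\zeta],\sK)$ and $J^*\Theta^k$. We also require that the identities defining the maps $[\zeta]$ hold at $x_0$, and that $\Theta^k(x_0)=0$ whenever $x_0\notin U_k$. Almost every point has these properties.

For $\zeta\in\cF$, we regard the restriction of $\zeta_n$ to $\Omega_U$ as an element of $\sH_n^\rho$. For fixed $\rho$, the projections of $\zeta_n$ onto $\sK_n^\rho$ are bounded in $L^2$. By Lemma \ref{press}, applied on a cube containing $U$, they form a test sequence on $U$. Hence \eqref{repr} and \eqref{inK} give
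\[
\liminf_n\,\dist^2(\zeta_n,\sK_n^\rho)\ge\rho^{-d}\int_U\dist^2([\zeta],\sK)\,dx' .
\]

Suppose that the assertion fails for some $e$. Then there are $\rho_j\to0$ and, for each $j$, arbitrarily large $n_j$ at which the error exceeds a fixed positive number. We write the index $j$ in place of $(n_j,\rho_j)$. If $n_j$ grows fast enough, the following hold for all $\zeta,\zeta'\in\cF$.
\begin{enumerate}[label=(\alph*)]
\item $\langle\zeta_j,\zeta'_j\rangle\to\langle[\zeta](x_0),[\zeta'](x_0)\rangle$.
\item $\liminf_j\dist(\zeta_j,\sK_j)\ge\dist([\zeta](x_0),\sK(x_0))$.
\item If $x_0\in U_k$, then after the change of variables $x'=x_0+\rho_jy$ the fields $\tau^k_j$ are equilibrated on $D$. Their resultants converge weakly to the constant $J^*\Theta^k(x_0)$.
\end{enumerate}
In (c), the thickness in case (P) becomes $h_{n_j}/\rho_j$, which we take to tend to zero. The change of variables multiplies the components of the divergence by $\rho_j$ or $\rho_j^2$, and the required bounds follow from the density of $\mu_k$. From now on we use the variable $y$.

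\step{2}{Periodic recovery sequences} Let $x_0\in U_k$. Write $\tau_j:=\tau_j^k$, $s_0:=J^*\Theta^k(x_0)$ and $a_j:=\frac12\dist^2(\tau_j,\sK_j)$. We claim that $a_j\to0$.

Let $\chi$ range over the plastically admissible fields in $\sH_j$, and let $v$ range over the periodic $H^1_{\rm loc}$ fields. The function
\[
L_j(\chi,v):=\tfrac12\|\chi-\tau_j\|_{\sH_j}^2-\int_{\Omega_D}\chi:E_jv
\]
is convex, continuous and coercive in $\chi$, and affine in $v$. By the minimax theorem \cite[Chapter VI, Proposition 2.3]{ET},
\[
a_j=\inf_\chi\sup_vL_j=\sup_v\inf_\chi L_j .
\]
Choose $v_j$ with zero mean such that $L_j(\chi,v_j)\ge a_j-1/j$ for every $\chi$. Taking the fields $\chi$ with $\|\chi\|_Y\le r$, we see that $E_jv_j$ is bounded in $L^1(\Omega_D)$. By the Poincar\'e--Korn inequality and Lemma \ref{comp}(a), every subsequence has a further one along which $v_j$ converges in $L^{4/3}_{\rm loc}$ to a periodic macroscopic displacement $v$.

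Now take $\chi=\phi\tau_j$, with $\phi\in C_c^\infty(D)$ and $0\le\phi\le1$. By (c) and Proposition \ref{divcurl},
\[
\limsup_ja_j\le C\|1-\phi\|_{L^4(D)}^2-\int_D\phi\,s_0\cdot d\cE v .
\]
As $\phi$ increases to $1_D$, the right-hand side tends to $-s_0\cdot\cE v(D)$. This is zero by \eqref{noslip}, and the claim follows.

\step{3}{Convergence of the responses} Let $\sigma_j(t)\in\sK_j$ be the states produced by $e$ in the cell laws. They are uniformly Lipschitz in time by Theorem \ref{moreau}. Along a subsequence, $\|\sigma_j(t)\|^2$ and $\langle\sigma_j(t),\zeta_j\rangle$ converge for all $t$ and all $\zeta\in\cF$. By (a) and the Riesz theorem, there are Lipschitz functions $\Sigma(t)\in\sH(x_0)$ and $\delta(t)\ge0$, vanishing at $t=0$, such that
\[
\|\sigma_j(t)-\zeta_j\|^2\to|\Sigma(t)-[\zeta](x_0)|^2+\delta(t),\qquad J_j^*\sigma_j(t)\to J(x_0)^*\Sigma(t).
\]
By (b) and Lemma \ref{hilbert}, $\Sigma(t)\in\sK(x_0)$.

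Test the cell law with the projection of $\tau_j^k$ onto $\sK_j$, integrate in time, and pass to the limit using Step 2. For a.e.\ $t$ we obtain
\[
\langle\dot\Sigma-J(x_0)\dot e,\ \Sigma-\Theta\rangle+\tfrac12\dot\delta\le0
\]
with $\Theta=\Theta^k(x_0)$, whenever $x_0\in U_k$. The other indices give $\Theta^k(x_0)=\Theta^0(x_0)$. Hence the inequality holds for every $\Theta\in\sK(x_0)$. The choice $\Theta=\Sigma(t)$ yields $\delta\equiv0$, and therefore $J(x_0)^*\Sigma=\cS_{x_0}[e]$. The convergence of $J_j^*\sigma_j$ is uniform in time by equicontinuity. This contradicts the choice of $(n_j,\rho_j)$.
\end{proof}

If the materials are mixtures of finitely many phases, then so are the periodic composites in the theorem. At Lebesgue points, their volume fractions converge to the local limiting fractions.

\begin{remark}[Cubic cells]
The shape of the cell matters. In case (B), let $K_n(x)$ be the ball of radius $k_n(x):=k(nx_2+\sqrt n\,x_1)$, where $k$ is $1$-periodic and equals $r$ and $R>r$ on the two halves of a period. Let $\mathbf t_n\to e_1$ be the unit tangent to the layers in the plane $x_3=0$. The fields $\sqrt2\,k_n\,\mathbf t_n\odot e_3$ are admissible and divergence-free, and their $13$ entries converge weakly to $(r+R)/(2\sqrt2)$. Now periodize on a cube of side $\rho$ with $\sqrt n\rho\in\frac12+\Z$. Across the faces orthogonal to $e_1$, strong layers meet weak ones. The mean value of $\tau_{13}$ for a periodic admissible equilibrated field equals its mean flux through such a face, so it cannot exceed $r/\sqrt2$.
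\end{remark}

\begin{remark}[The slip law is independent information]\label{rem:layer}
In case (B), let $\omega=(-1,1)^3$ and let $\A_n$ be the identity. Compare the homogeneous material $K_n=B_R$ with the material in which $B_R$ is replaced by $B_r$, $r<R$, in the layer $|x_1|<1/n$. By Theorem \ref{thm:per}, both sequences have the same operators $\cS_x$ almost everywhere.

For the data $f=0$ and $w=t\,x_1e_2$, the stress of the homogeneous body is constant in space, with $\sigma_{12}=\min\{t/2,R/\sqrt2\}$. For the layered sequence, apply Proposition \ref{divcurl} with $v_n=\psi(nx_1)e_2$, where $\psi$ is smooth and increases from $0$ to $1$ on $(-1,1)$. It shows that every constant $s\in\Keff$ satisfies $|s_{12}|\le r/\sqrt2$. The two limit stresses therefore differ for $t>\sqrt2\,r$. In contrast with linear elasticity, no pointwise constitutive law can describe all limits.
\end{remark}

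\end{document}
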